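# The dynamical exponent of the multi-species ASEP on a ring is 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the spectral gap of the multi-species asymmetric simple exclusion process on a ring, up to constants that depend only on the two hopping rates. The bounds are uniform in the length $L$, the number of species and their multiplicities. At fixed positive densities the gap has order $L^{-3/2}$. Arita, Kuniba, Sakai and Sawabe derived this exponent from a conjecture and from Bethe ansatz asymptotics, and we use neither. We also show that their spectral inclusion is an equality in a half-plane, and we prove their conjecture for an open set of densities.

## 1. Introduction

Each site of $\mathbb Z_L$, $L\ge3$, carries a species in $\{1,\dots,N\}$. Neighbours $\alpha\beta$ become $\beta\alpha$ at rate $p$ if $\alpha>\beta$, and at rate $q$ if $\alpha<\beta$. The multiplicities $m_1,\dots,m_N\ge1$ are conserved. As in [AKSS], we label this sector by
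$$\mathfrak s=\{m_1+\dots+m_j:1\le j<N\}\subseteq\{1,\dots,L-1\}.$$
Let $\operatorname{Spec}(\mathfrak s)$ be the multiset of eigenvalues of the generator. For $\mathfrak s\neq\emptyset$ put
$$\operatorname{gap}(\mathfrak s)=\min\{-\operatorname{Re}E:0\ne E\in\operatorname{Spec}(\mathfrak s)\},\qquad k(\mathfrak s)=\min_{a\in\mathfrak s}\min(a,L-a).$$

### Previous results

Arita, Kuniba, Sakai and Sawabe [AKSS] proved the inclusion $\operatorname{Spec}(\mathfrak s)\subseteq\operatorname{Spec}(\mathfrak t)$ for $\mathfrak s\subseteq\mathfrak t$, and a duality between complementary sectors. Their Conjecture 3.1 states that
$$\operatorname{gap}(\mathfrak s)=\min_{a\in\mathfrak s}\operatorname{gap}(\{a\}).\tag{1}$$
Their main conclusion is that $1/\operatorname{gap}$ has order $L^{3/2}$ at fixed densities when $p\ne q$. It rests on (1) and on the one-species Bethe ansatz calculations [GS, K, GM]. Those calculations do not prove that the selected Bethe solution gives the gap.

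The rigorous results that I know of are the following.

- For $p=q$, (1) follows from the theorem of Caputo, Liggett and Richthammer [CLR].
- For one totally asymmetric species with $k\le L/2$ particles, Schmid and Sly [SS] proved that the mixing time and the coalescence time of two second class particles have order $L^2/\sqrt k$. When $pq=0$, their coalescence theorem gives Proposition 7 below for large $k$, and hence the corresponding lower bounds on gaps.
- For one species with $p,q>0$, symmetrisation gives a gap of at least $cL^{-2}$ (see [Fi]). Aggarwal, Corwin and Schmid [ACS] recently proved convergence to the periodic KPZ fixed point. Both [SS] and [ACS] list the mixing time $L^2/\sqrt k$ as a conjecture.

### New results

Fix $p,q\ge0$ with $p\ne q$. Throughout, $c$ and $C$ are positive constants depending only on $p$ and $q$.

**Theorem 1.** For every $L\ge3$ and every sector $\mathfrak s\ne\emptyset$,
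$$c\,\frac{\sqrt{k(\mathfrak s)}}{L^2}\le\operatorname{gap}(\mathfrak s)\le C\,\frac{\sqrt{k(\mathfrak s)}}{L^2}.$$
In particular, at fixed positive densities the dynamical exponent is $3/2$ for any number of species, and (1) holds up to a constant factor in every sector.

**Theorem 2.** If $\mathfrak s\subsetneq\mathfrak t$, then $\operatorname{Spec}(\mathfrak s)$ and $\operatorname{Spec}(\mathfrak t)$ coincide, with multiplicities, in the half-plane
$$\operatorname{Re}E>-c\sqrt{k(\mathfrak t\setminus\mathfrak s)}\,/L^2.$$
Moreover, there is $K=K(p,q)$ such that (1) holds exactly whenever some $a\in\mathfrak s$ satisfies $k(\mathfrak s\setminus\{a\})\ge K\,k(\{a\})$. For example, it holds when $N\ge3$ and $Km_1\le\min(m_2,m_N)$.

**Corollary 3.** With $k=k(\mathfrak s)$, the worst-case total variation mixing time satisfies
$$cL^2/\sqrt k\le t_{\rm mix}(1/4)\le CL^2\log(k+1)/\sqrt k.$$

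For one species, this proves the mixing conjecture up to a logarithmic factor. With $L$ distinct species, it gives the exact order $L^2$. We do not obtain the sharp constant in Theorem 1, nor (1) in all sectors.

### Method and credits

Both bounds in Theorem 1 come from one kernel, a "soft minimum" of the difference of two height functions. Its average solves the Poisson equation for the current, which leads to fast coalescence. As an operator it commutes with the generator, and its Brownian limit has a nonzero eigenvalue. This forces the generator to have a slow eigenvalue. Since the generator is not normal, slow mixing alone would not force one.

The identity satisfied by the kernel is a relative of the ASEP self-dualities [Sc, CFG] and of the $q$-oscillator form of Baxter's $Q$-operator [LP]. Lemma 9 essentially bounds the diffusion constant computed by Derrida and Mallick [DM], and we prove it directly. The use of labels with geometric tails in Section 4 follows Balázs and Seppäläinen [BS].

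## 2. Preliminaries

By reflection and a change of time scale, assume $p=1$ and $0\le q<1$. Put $\kappa=(1+q)/(1-q)$.

In the *basic coupling*, each bond $(x,x+1)$ rings at rate $1+q$. At each ring a coin is tossed. With probability $1/(1+q)$ the larger of the two species is put on the right, and otherwise it is put on the left. All configurations use the same rings and coins. This rule commutes with merging consecutive species.

Sections 2–5 concern one species. Let $\Omega_k$ be the set of $k$-subsets of $\mathbb Z_L$, identified with their indicator functions. Let $\mathcal L$ be the generator, and $P_t=e^{t\mathcal L}$. Exchanging particles with holes and reflecting the ring preserves the coupling, so in the final estimates we may assume $k\le L/2$.

Let $b(\eta)$ be the number of bonds on which $\eta$ reads $10$. It equals the number on which $\eta$ reads $01$. Hence the uniform measure on $\Omega_k$ is stationary, and the adjoint $\mathcal L^*$ is the ASEP with reversed jump directions. Norms and $\mathbb E_\xi$ refer to this measure. The current and its mean are
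$$j(\eta)=(1-q)b(\eta),\qquad J_k=(1-q)\frac{k(L-k)}{L-1}.$$
If $\eta$ reads $10$ on $(x,x+1)$, let $\nabla_xf(\eta)$ be the change in $f$ when that particle jumps. The Dirichlet form is
$$\mathcal E(f)=-\operatorname{Re}\langle f,\mathcal Lf\rangle=\frac{1+q}2\,\mathbb E_\eta\sum_{x:\ \eta(x)=1,\ \eta(x+1)=0}|\nabla_xf(\eta)|^2.$$

Define the periodic height function and its oscillation by
$$h_\eta(z)=\sum_{x=1}^z\Big(\frac kL-\eta(x)\Big),\qquad d(\eta)=\max h_\eta-\min h_\eta.$$
For $\eta,\eta'\in\Omega_k$ we have $|d(\eta)-d(\eta')|\le|\eta\setminus\eta'|$. We use two standard facts about a uniform $\xi\in\Omega_k$, where $1\le k\le L/2$.

**(F1)** Put $\sigma^2=k(L-k)/L\in[k/2,k]$. Along any sequence with $k\to\infty$, the process $h_\xi(\lfloor L\,\cdot\rfloor)/\sigma$ converges in law to the standard Brownian bridge [Bi, Theorem 24.1].

**(F2)** $\mathbb E\,d(\xi)^4\le Ck^2$. To see this, apply Doob's inequality to the martingale $h_\xi(z)/(L-z)$ on half of the ring. Then bound the fourth moment by the binomial one [H, Theorem 4]. The other half is symmetric.

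## 3. The soft minimum

Let $G$ and $(G_x)$ be independent random variables with $\mathbb P(G\ge i)=\mathbb P(G_x\ge i)=q^i$ for integers $i\ge0$. For $\eta,\xi\in\Omega_k$, let $S$ be any function on $\mathbb Z_L$ with
$$S(x)-S(x-1)=\xi(x)-\eta(x).$$
Define
$$M(S)=\min_x\big(S(x)-G_x\mathbf 1\{S(x)<S(x-1)\}\big),\qquad \mu(S)=\mathbb E\,M(S),$$
$$r(\eta,\xi)=\mu(S)-\bar S,\qquad u(\eta)=L\,\mathbb E_\xi\, r(\eta,\xi),$$
where $\bar S$ is the average of $S$. The kernel $r$ does not depend on the additive constant in $S$. The function $u$ is defined for all particle numbers $0\le k\le L$. Since $S$ has at most $k$ down steps,
$$0\le\min S-\mu(S)\le C\log(k+1).\tag{2}$$

**Lemma 4.** We have
$$\mathcal L_\eta r-\mathcal L^*_\xi r=\frac{j(\xi)-j(\eta)}L,\qquad\text{and hence}\qquad\mathcal Lu=J_k-j.\tag{3}$$
If $\eta$ reads $10$ on $(x,x+1)$, then
$$\mathbb E_\xi|\nabla_xr(\eta,\xi)|\le\frac{\kappa(\nabla_xu(\eta)+1)+1}L.\tag{4}$$

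*Proof.* Let a move on the bond $(x,x+1)$ change $S$ only at $x$. Put $z=S(x-1)$. Let $Y\le z$ be the minimum of the terms of $M(S)$ at the sites other than $x$ and $x+1$.

If neither configuration can move on the bond, the bond contributes nothing. If exactly one can move, the move exchanges a flat step with a non-flat step. This does not change the law of $M(S)$.

If both can move, there are three possible shapes:

- flat, for $(\eta,\xi)=(10,10)$ or $(01,01)$, with $\mu=\mathbb E\min(Y,z)$;
- a valley, for $(10,01)$, with $\mu=\mathbb E\min(Y,z-1-G)$;
- a peak, for $(01,10)$, with $\mu=\mathbb E\min(Y,z-G)$.

Put $\gamma=\mu(\text{flat})-\mu(\text{valley})\ge0$. Since $G$ is memoryless, $\mu(\text{flat})-\mu(\text{peak})=q\gamma$. The bond terms of $\mathcal L_\eta$ and $\mathcal L_\xi^*$ therefore act identically on $\mu$. Both give $-q\gamma$ at a flat shape, $\gamma$ at a valley and $q^2\gamma$ at a peak.

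A right jump of $\eta$ or a left jump of $\xi$ raises $\bar S$ by $1/L$, and the opposite jumps lower it by $1/L$. This proves the first identity in (3). Averaging over $\xi$ gives the second.

For (4), note that $\nabla_xr+1/L$ equals $\gamma$ if $\xi$ reads $01$, equals $-q\gamma$ if $\xi$ reads $10$, and vanishes otherwise. The number $\gamma$ is unchanged when the two entries of $\xi$ are swapped. Thus
$$\mathbb E_\xi|\nabla_xr+1/L|=\kappa\,\mathbb E_\xi(\nabla_xr+1/L)=\kappa(\nabla_xu+1)/L.\qquad\square$$

**Lemma 5.** Put $C_0=2/(1-q)$. If $x\notin\eta$, then $|u(\eta\cup\{x\})-u(\eta)|\le C_0L$.

*Proof.* Let $\xi$ be uniform in $\Omega_k$, and let $y$ be a uniformly chosen hole of $\xi$. Then $\xi\cup\{y\}$ is uniform in $\Omega_{k+1}$. The path $S'$ of $(\eta\cup\{x\},\xi\cup\{y\})$ can be normalised so that $S'-S$ takes values in $\{0,1\}$. The steps of the two paths differ only at $x$ and $y$. Hence $|M(S')-M(S)|\le1+G_x+G_y$ and $|\bar S'-\bar S|\le1$. Taking expectations proves the lemma. $\square$

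## 4. Coalescence

**Proposition 6.** Couple two processes on $\Omega_k$ from arbitrary initial states, and let $n_t=|\eta_t\setminus\eta_t'|$. Then
$$\mathbb E\,n_t\le\frac{25L^2}{(1-q)^2\,t}.$$

*Proof.* Let $\mathcal G$ be the generator of the coupled pair. Call a bond *opposed* if one configuration reads $10$ on it and the other reads $01$. Let $\mathcal N$ be the number of opposed bonds. Then $\mathcal Gn=-(1+q)\mathcal N$. Put
$$V=u(\eta\cup\eta')+u(\eta\cap\eta')-u(\eta)-u(\eta').$$
By Lemma 5, $|V|\le2C_0Ln$.

On a bond that is not opposed, the two configurations are ordered, so a ring commutes with union and intersection. On an opposed bond, the union reads $11$ and the intersection reads $00$, so their own dynamics would not change them. In the coupled process, a ring there removes one particle from the union and adds one to the intersection. We also have
$$b(\eta\cup\eta')+b(\eta\cap\eta')=b(\eta)+b(\eta')-\mathcal N.$$
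Therefore (3) and Lemma 5 give
$$\mathcal GV\le J_{k+n}+J_{k-n}-2J_k+(1-q)\mathcal N+2(1+q)C_0L\,\mathcal N.$$
The second difference of $J$ here equals $-2(1-q)n^2/(L-1)$. So $\Psi=V+3C_0Ln$ satisfies
$$C_0Ln\le\Psi\le5C_0Ln,\qquad\mathcal G\Psi\le-2(1-q)n^2/L.$$
By Jensen's inequality, $\psi(t)=\mathbb E\Psi_t$ obeys $\psi'\le-2(1-q)\psi^2/(25C_0^2L^3)$. Hence $\psi(t)\le25C_0^2L^3/(2(1-q)t)$. Dividing by $C_0L$ gives the claim. $\square$

At time $BL^2/\sqrt k$, this leaves at most about $\sqrt k/B$ discrepancies. To remove a single pair of discrepancies on the same time scale, we place it at the edge of a cloud of $\sqrt k$ auxiliary pairs.

**Proposition 7.** For $1\le k\le L/2$ and all $\eta,\eta'\in\Omega_k$,
$$\mathbb P(\eta_t\ne\eta'_t)\le Ck\exp(-ct\sqrt k/L^2).$$

*Proof.* Call two configurations *neighbours* if $|\eta\setminus\eta'|=1$. Any two configurations are joined by a chain of at most $k$ such pairs. Neighbours remain neighbours until they coalesce. By a union bound and the Markov property, it suffices to show that any two neighbours coalesce by time $CL^2/\sqrt k$ with probability at least $c$.

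For bounded $k$ this follows from Proposition 6. From now on $k$ is large, in terms of $q$ only.

*Step 1: regularisation.* Couple $\eta_t$ with a stationary copy. Proposition 6 and (F2) give $\mathbb E\,d(\eta_t)\le C\sqrt k$ at $t=L^2/\sqrt k$. So there is $K_0=K_0(q)$ such that, with probability at least $1/2$, both configurations have $d\le K_0\sqrt k$ at that time. We may therefore assume that this bound holds initially.

*Step 2: the cloud.* Rotate the ring, and exchange $\eta$ with $\eta'$ if necessary, so that $\eta'$ is obtained from $\eta$ by moving a particle from $0$ to some $y\in[L/2,L)$. Put $m=\lfloor\sqrt k\rfloor$.

The configuration $\eta$ has at least $k/8-1-K_0\sqrt k\ge m$ particles in $(0,L/8)$. The same lower bound holds for its holes in $(3L/8,L/2)$. Obtain $\eta''$ from $\eta'$ by moving $m-1$ of these particles to $m-1$ of these holes.

Call the sites of $\eta_t\setminus\eta_t''$ *pluses*, and those of $\eta_t''\setminus\eta_t$ *minuses*. In the rest of this proof, $n_t$ is the number of pluses. Discrepancies keep their cyclic order, so the ring always carries $n_t$ pluses followed by $n_t$ minuses. A plus and a minus annihilate when a bond joining them rings. Call the annihilation *inner* if the bond reads $+-$, and *outer* if it reads $-+$. Let $\alpha_t\le m$ be the number of outer annihilations up to time $t$.

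Let $\Delta_t$ be the function on $\mathbb Z_L$ with increments $\eta_t-\eta_t''$. Normalise it by requiring that $\min\Delta_0=0$ and that a ring on $(z,z+1)$ changes only $\Delta(z)$. Then $\min\Delta_t=\alpha_t$ and $\max\Delta_t=\alpha_t+n_t$. By (3),
$$X_t=u(\eta''_t)-u(\eta_t)+\sum_z\Delta_t(z)$$
is a martingale. By Lemma 5,
$$X_t/L\le\alpha_t+(1+2C_0)n_t.\tag{5}$$

Initially, $X_0/L=\mathbb E_\xi[\mu(S+\Delta_0)-\mu(S)]$ with $S=h_\eta-h_\xi$. We have $\Delta_0\ge0$ everywhere, and $\Delta_0=m$ on $I=[L/8,3L/8]$. By (F1), the event
$$h_\xi(\lfloor L/4\rfloor)\ge\max_{z\notin I}h_\xi(z)+(K_0+1)\sqrt k$$
has probability at least some $\delta=\delta(q)>0$. On this event $\min_IS+m\le\min_{I^c}S$, so $\min(S+\Delta_0)=\min S+m$. With (2), this gives
$$X_0/L\ge\delta m-C\log(k+1).$$

Take $T=BL^2/\sqrt k$ with $B=B(q)$ large. The martingale property, (5) and Proposition 6 give $\mathbb E\alpha_T\ge\delta m/2$. Since $\alpha_T\le m$, the event $\mathcal A=\{\alpha_T\ge\delta m/4\}$ has probability at least $\delta/4$.

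*Step 3: following the original pair.* Label the initial pluses $0,\dots,m-1$ from left to right, and the initial minuses $0,\dots,m-1$ from right to left. The sites $0$ and $y$ both receive label $0$. Initially the triple $(\eta,\eta',\eta'')$ takes the following values:

- $111$ or $000$ away from the pluses and minuses;
- $100$ at one *marked* plus, and $110$ at the other pluses;
- $011$ at one *marked* minus, and $001$ at the other minuses.

Both marks start at label $0$. A ring on two comparable triples only sorts them. A ring on an unmarked plus and an unmarked minus produces $111$ and $000$. So this description persists until a marked discrepancy is annihilated. If the two marked discrepancies annihilate each other, then $\eta$ and $\eta'$ coalesce.

A mark changes its label only at a ring between two discrepancies of the same sign, with labels $\ell$ and $\ell+1$. If the mark is on one of them, it goes to $\ell$ with probability $1/(1+q)$, and to $\ell+1$ otherwise.

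Rings between discrepancies of the same sign do not change $(\eta,\eta'')$. Draw their coins from a separate independent sequence, and condition on all ring times and all other coins. This fixes the path of $(\eta,\eta'')$, and hence the event $\mathcal A$. Define the two label processes for all times by the rule above. They are conditionally independent. Each update is monotone and preserves the law of $G$. So at any time determined by the conditioning, each label is stochastically dominated by $G$.

On $\mathcal A$, let $\tau\le T$ be the time of the first outer annihilation. It removes the two discrepancies with label $0$. At least $\delta m/4$ pairs are present just before $\tau$. So each earlier annihilation removed a pair with a common label $\ell\ge\delta m/4$, and each such $\ell$ was removed at most once. The conditional probability that both marks avoid these removals and have label $0$ just before $\tau$ is at least
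$$(1-q)^2-2\sum_{\ell\ge\delta m/4}q^\ell\ge\tfrac12(1-q)^2.$$
Hence $\mathbb P(\eta_T=\eta'_T)\ge\delta(1-q)^2/8$. $\square$

## 5. A slow eigenvalue

**Proposition 8.** For $1\le k\le L/2$, the generator on $\Omega_k$ has an eigenvalue $E\ne0$ with $-\operatorname{Re}E\le C\sqrt k/L^2$.

Let $Rg(\eta)=\mathbb E_\xi[r(\eta,\xi)g(\xi)]$. Let $\Pi$ be the orthogonal projection onto functions of mean zero, and put $A=\Pi R\Pi$. If $g$ has mean zero, (3) shows that $\mathcal LRg-R\mathcal Lg$ is constant. Therefore
$$A\mathcal L=\mathcal LA.\tag{6}$$
Let $\tilde r$ be the kernel of $A$, which is $r$ centred in both variables. By (2), $|r|\le d(\eta)+d(\xi)+C\log(k+1)$. So (F2) gives
$$\|\tilde r\|_4\le4\|r\|_4\le C\sqrt k.\tag{7}$$

### 5.1 The operator $R$ is smoothing

**Lemma 9.** We have $\mathcal E(u)\le2k^{3/2}$. Consequently, for every $g$,
$$\mathcal E(Rg)\le C\|g\|_\infty^2\,k^{3/2}/L^2.\tag{8}$$

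*Proof.* By (4) and the bound $b\le k$, we have $\mathcal E(Rg)\le C\|g\|_\infty^2(\mathcal E(u)+k)/L^2$. So it suffices to prove the first claim. By (3),
$$\mathcal E(u)=(1-q)L\operatorname{Cov}\big(r(\eta,\xi),b(\eta)\big),\tag{9}$$
where $\eta$ and $\xi$ are independent and uniform.

Let $w$ be a word with $n$ up steps and $n$ down steps. Let $s_1,\dots,s_{2n}$ be its partial sums, so $s_{2n}=0$, and let $\bar s(w)$ be their average. Define $M(w)$ and $\mu(w)$ from this path as before. Put $r^\circ(w)=\mu(w)-\bar s(w)$, which is invariant under cyclic shifts of $w$. All these quantities are $0$ for the empty word. Let $a_n=-\mathbb E\mu(w)$ for uniform $w$. By symmetry, also $a_n=-\mathbb E r^\circ(w)$.

*Step 1: reduction to $a_n$.* Normalise $S(0)=0$, and let $w$ be the word of non-flat steps of $S$. Then $n=|\eta\setminus\xi|$ and $\mu(S)=\mu(w)$. The reflection $x\mapsto L+1-x$ preserves $b$ and changes the sign of $r-r^\circ=\bar s-\bar S$. Hence $\operatorname{Cov}(r,b)=\operatorname{Cov}(r^\circ,b)$.

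Now read $w$ from a uniformly chosen non-flat site, which does not change $r^\circ$. Given $n\ge1$, the following three objects are uniform and independent:

- the word $w$;
- the composition of $L$ formed by the $2n$ distances between successive non-flat sites;
- the choice of the $k-n$ flat sites that are occupied.

A given distance equals $1$ with probability $(2n-1)/(L-1)$.

Let $v(w)$ count the cyclic occurrences of (up, down) in $w$. There are then $n-v$ occurrences of (down, down). Now $b$ equals $k$ minus the number of bonds on which $\eta$ reads $11$. Given $w$, the expected number of such bonds that touch a flat site depends only on $n$. Also $n$ is independent of $\eta$, so $\mathbb E[b\mid n]=\mathbb Eb$. It follows that
$$\mathbb E[b\mid w]-\mathbb Eb=\frac{2n-1}{L-1}\big(v-\mathbb E[v\mid n]\big).$$

By cyclic invariance, and since $\mathbb E[v\mid n]=n^2/(2n-1)$,
$$\operatorname{Cov}(r^\circ,v\mid n)=\frac{n^2}{2n-1}\Big(\mathbb E[r^\circ\mid n,\ w\text{ begins with (up, down)}]+a_n\Big).$$
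Deleting this initial pair cannot decrease $\mu$, and the conditional mean of $\bar s$ is $1/(2n)$. So the conditional expectation above is at most $-a_{n-1}$. Thus
$$\operatorname{Cov}(r,b)\le\frac{\mathbb E[n^2(a_n-a_{n-1});\ n\ge1]}{L-1}.\tag{10}$$

*Step 2: a formula for $a_n$.* We claim that
$$a_n=\sum_{i\ge1}\frac{1+q^i}{1-q^i}\,B_{n,i},\qquad B_{n,i}=\binom{2n}{n+i}\Big/\binom{2n}n.\tag{11}$$
Let $Q_N$ be the matrix indexed by $0,\dots,N-1$ whose only nonzero entries are $Q_N(i,i+1)=1$ and $Q_N(i,i-1)=1-q^i$. Consider the path that starts at $i$ and follows $w$. If $i+\max s<N$, its weight is $\mathbb P(i+M(w)\ge0)$. Hence, as $N\to\infty$,
$$\operatorname{Tr}Q_N^{2n}=\sum_w\big(N-\max s+\mu(w)\big)+o(1).\tag{12}$$

The determinants $D_N=\det(1+z^2-zQ_N)$ satisfy
$$D_{N+1}=(1+z^2)D_N-z^2(1-q^N)D_{N-1},\qquad D_0=1,\quad D_1=1+z^2.$$
So they are the Rogers–Szegő polynomials $D_N=\sum_i\binom Ni_qz^{2i}$. By Euler's identity, they converge coefficientwise to $\prod_{l\ge0}(1-q^lz^2)^{-1}$. The logarithm of this product is $\sum_{i\ge1}z^{2i}/(i(1-q^i))$.

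Write the eigenvalues of $Q_N$ as $y_l+y_l^{-1}$, so that $D_N=\prod_l(1-zy_l)(1-z/y_l)$. Comparing logarithms gives $\sum_l(y_l^{2i}+y_l^{-2i})\to-2/(1-q^i)$. The binomial theorem then yields
$$\operatorname{Tr}Q_N^{2n}=N\binom{2n}n-\sum_{i\ge1}\binom{2n}{n+i}\frac2{1-q^i}+o(1).$$
By the reflection principle, $\sum_w\max s=\sum_{i\ge1}\binom{2n}{n+i}$. Comparison with (12) proves (11).

*Step 3: conclusion.* For $i\le n$ we have $B_{n-1,i}=(1-i^2/n^2)B_{n,i}$, so $B_{n,i}$ is nondecreasing in $n$. Put $\omega_n=4^n/\binom{2n}n$. Then $\sum_{i\ge1}B_{n,i}=(\omega_n-1)/2$, and $\omega_n\le2\sqrt n$ for $n\ge1$. By (11),
$$a_n-a_{n-1}\le\frac\kappa2(\omega_n-\omega_{n-1})=\frac{\kappa\,\omega_n}{4n}\le\frac\kappa{2\sqrt n}.$$
Insert this in (10) and (9), and use $n\le k$. $\square$

### 5.2 The operator $A$ has a large eigenvalue

**Lemma 10.** There is $k_0=k_0(q)$ such that, for $k_0\le k\le L/2$, the operator $A$ has an eigenvalue $\lambda$ with $|\lambda|\ge c\sqrt k$.

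*Proof.* Let $\beta_1,\beta_2,\beta_3$ be independent Brownian bridges on $[0,1]$, each with variance parameter $1/2$. Put
$$\rho_{ij}=\min(\beta_i-\beta_j)-\int_0^1(\beta_i-\beta_j).$$
Write the orthogonal decomposition
$$\rho_{ij}=\text{const}+f_1(\beta_i)+f_2(\beta_j)+\tilde\rho_{ij},$$
where $f_1$ and $f_2$ are centred and $\tilde\rho$ is centred in both variables. Let $A_\infty$ be the Hilbert–Schmidt operator with kernel $\tilde\rho$.

Take any sequence of pairs $(L,k)$ with $k\to\infty$ and $k\le L/2$. By (F1) and Skorokhod's theorem, we can realise the uniform configurations on one probability space so that $h/(\sigma\sqrt2)$ converges uniformly to a bridge, almost surely. Pull the kernels back to this space. This does not change their nonzero eigenvalues.

By (2), $r/(\sigma\sqrt2)\to\rho$ almost surely. By (7), the convergence also holds in $L^2$. So $A/(\sigma\sqrt2)\to A_\infty$ in Hilbert–Schmidt norm. A nonzero eigenvalue of a compact operator persists under small perturbations in norm. It therefore suffices to show that $A_\infty$ has a nonzero eigenvalue. By Lidskii's theorem, this follows if $\operatorname{Tr}A_\infty^2\ne0$.

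Orthogonality of the decomposition gives
$$\operatorname{Tr}A_\infty^2=\mathbb E[\tilde\rho_{12}\tilde\rho_{21}]=\tfrac12\operatorname{Var}(\rho_{12}+\rho_{21})-\tfrac13\operatorname{Var}(\rho_{12}+\rho_{23}+\rho_{31}).\tag{13}$$
Here $-(\rho_{12}+\rho_{21})$ is the range of a standard Brownian bridge. Its variance is $\pi^2/6-\pi/2$ [Fe].

The second variance is that of $W=\sum_{i\in\mathbb Z_3}\max(\beta_{i+1}-\beta_i)$. To compute it, we use the expansion of the Dirichlet heat trace of a polygon $D$ with angles $\theta_i$ [vdBS]:
$$Z_D(t)=\frac{|D|}{4\pi t}-\frac{|\partial D|}{8\sqrt{\pi t}}+\sum_i\frac{\pi^2-\theta_i^2}{24\pi\theta_i}+o(1),\qquad t\downarrow0.$$
In the plane $x_1+x_2+x_3=0$, consider the equilateral triangle
$$D_a=\{x_{i+1}-x_i<a/3\text{ for all }i\in\mathbb Z_3\}.$$
Its area is $a^2/(2\sqrt3)$ and its perimeter is $\sqrt6\,a$.

The projection $\beta$ of $(\beta_1,\beta_2,\beta_3)$ onto this plane is, after a time change, the bridge of the heat kernel at time $1/4$. The set of $x$ with $x+\beta\subset D_a$ is a translate of $D_{a-W}$, and is empty if $W\ge a$. Therefore
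$$Z_{D_a}(1/4)=\frac{\mathbb E(a-W)_+^2}{2\sqrt3\,\pi}.$$
On the other hand, scaling and the heat trace expansion give, as $a\to\infty$,
$$Z_{D_a}(1/4)=\frac{a^2}{2\sqrt3\,\pi}-\frac{\sqrt6\,a}{4\sqrt\pi}+\frac13+o(1).$$
Since $W\in L^2$, we have $\mathbb E(a-W)_+^2=\mathbb E(a-W)^2+o(1)$. Comparing coefficients gives $\mathbb EW=3\sqrt{\pi/8}$ and $\mathbb EW^2=2\pi/\sqrt3$. So (13) becomes
$$\operatorname{Tr}A_\infty^2=\frac\pi{24}\Big(2\pi+3-\frac{16}{\sqrt3}\Big).$$
This is positive, because $2\pi+3>9.28$ and $16/\sqrt3<9.24$. $\square$

### 5.3 Proof of Proposition 8 for $k\ge k_0$

Take $\lambda$ from Lemma 10. By (6), there is a function $f$ with $\|f\|_2=1$, $Af=\lambda f$ and $\mathcal Lf=Ef$. It lies in the range of $A$, so it has mean zero. The chain is irreducible, so $E\ne0$. From $f=Af/\lambda$ and (7) we get $\|f\|_4\le C$.

Put $g=\Pi(f\mathbf 1\{|f|\le B\})$ and $\varphi=Ag/\lambda$. Then $\|g\|_\infty\le2B$ and $\|f-g\|_2\le C/B$. Since $\|A\|/|\lambda|\le C$, we can fix $B=B(q)$ so that $\|\varphi-f\|_2\le1/8$.

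By (6), $P_t\varphi=\lambda^{-1}\Pi RP_tg$. Also $\|P_tg\|_\infty\le2B$. So (8) gives, for all $t\ge0$,
$$-\frac d{dt}\|P_t\varphi\|_2^2=2\,\mathcal E(P_t\varphi)\le C\sqrt k/L^2.$$
Since $\|\varphi\|_2\ge7/8$, we have $\|P_t\varphi\|_2\ge5/8$ at $t=cL^2/\sqrt k$, for $c$ small enough. At this time,
$$e^{t\operatorname{Re}E}=\|P_tf\|_2\ge\tfrac58-\tfrac18=\tfrac12.$$
Hence $-\operatorname{Re}E\le C\sqrt k/L^2$. $\square$

### 5.4 Proof of Proposition 8 for $k<k_0$

It suffices to fix $k$ and let $L\to\infty$. Let $\mathcal L^0$ have the same off-diagonal entries as $\mathcal L$, and constant diagonal $-(1+q)k$. Then $0\le e^{t\mathcal L^0}\le P_t$ entrywise.

The operator $\mathcal L^0$ describes independent walkers killed on collision. It has the eigenbasis $\det(e^{i\theta_ax_b})_{a,b\le k}$, where $x_1<\dots<x_k$ are the particle positions and $\theta_a=2\pi\nu_a/L$. Here $\nu_1<\dots<\nu_k$ range over $(\mathbb Z+\frac{k-1}2)\cap(-L/2,L/2]$. Let $\Theta f(\eta)=f(\eta-1)$ be the rotation operator. Then
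$$\operatorname{Tr}(P_t\Theta^\ell)\ge\operatorname{Tr}(e^{t\mathcal L^0}\Theta^\ell)=\sum_{\nu_1<\dots<\nu_k}\prod_a\exp\big(t(e^{i\theta_a}+qe^{-i\theta_a}-1-q)-i\ell\theta_a\big).$$

Take $t=sL^2$ and $\ell=\lfloor(1-q)t\rfloor$. Each factor has modulus at most $e^{-8s\nu_a^2}$, and converges to $e^{-2\pi^2(1+q)s\nu_a^2}$ as $L\to\infty$. The limiting sum tends to infinity as $s\downarrow0$. So we can fix $s>0$ such that $\operatorname{Tr}(P_t\Theta^\ell)\ge2$ for all large $L$.

The unitary operator $\Theta$ commutes with $\mathcal L$, and the constants contribute $1$ to the trace. Hence
$$1\le\sum_{E\ne0}e^{t\operatorname{Re}E}\le e^{-t\operatorname{gap}/2}\sum_Ee^{t\operatorname{Re}E/2}\le e^{-t\operatorname{gap}/2}\operatorname{Tr}e^{t\mathcal S/2},$$
where $\mathcal S=(\mathcal L+\mathcal L^*)/2$. For the last inequality, take an orthonormal basis in which $\mathcal L$ is triangular. The numbers $\operatorname{Re}E$ are then the diagonal entries of $\mathcal S$, and Jensen's inequality applies.

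The operator $\mathcal S$ generates symmetric exclusion. For that process, Liggett's inequality [Li, Proposition VIII.1.7] and self-duality give
$$\mathbb P_\eta(\eta_{t/2}=\eta)\le\prod_{x\in\eta}\mathbb P_\eta(x\in\eta_{t/2}).$$
Each factor is a sum of $k$ random walk transition probabilities at time $sL^2/2$, so it is $O(1/L)$. There are at most $L^k$ states, so $\operatorname{Tr}e^{t\mathcal S/2}$ is bounded in $L$. Therefore $\operatorname{gap}\le C/L^2$. $\square$

## 6. Proofs of the main results

Let $\zeta$ be a configuration in a sector $\mathfrak t$. For $a=m_1+\dots+m_j\in\mathfrak t$, put $\zeta^a=\{x:\zeta(x)>j\}\in\Omega_{L-a}$. These sets determine $\zeta$. Under the basic coupling, each of them evolves as a one-species process. Write $k_a=\min(a,L-a)$.

**The half-plane statement in Theorem 2.** By removing one element at a time, we may assume $\mathfrak s=\mathfrak t\setminus\{a\}$. Merging the two species separated by $a$ defines a linear map $\Phi$ on complex measures. As in [AKSS], $\Phi$ is surjective and intertwines the two semigroups. So $\operatorname{Spec}(\mathfrak t)$ is the multiset union of $\operatorname{Spec}(\mathfrak s)$ and the spectrum on $\ker\Phi$.

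This kernel is spanned by the differences $\delta_\zeta-\delta_{\chi}$ with $\zeta^{a'}=\chi^{a'}$ for all $a'\ne a$. Such a pair coalesces as soon as $\zeta^a_t=\chi^a_t$. By Proposition 7,
$$\|(\delta_\zeta-\delta_\chi)P_t\|_1\le Ck_a\,e^{-ct\sqrt{k_a}/L^2}.$$
Letting $t\to\infty$ shows that every eigenvalue on $\ker\Phi$ has real part at most $-c\sqrt{k_a}/L^2$. $\square$

**Theorem 1.** Since $\operatorname{Spec}(\emptyset)=\{0\}$, the lower bound is the half-plane statement for $\emptyset\subsetneq\mathfrak s$. The spectral inclusion gives $\operatorname{gap}(\mathfrak s)\le\operatorname{gap}(\{a\})$ for every $a\in\mathfrak s$. Choose $a$ with $k_a=k(\mathfrak s)$ and apply Proposition 8. $\square$

**The rest of Theorem 2.** Take $K>(C/c)^2$, with $C$ from Proposition 8 and $c$ from the half-plane statement. An eigenvalue attaining $\operatorname{gap}(\{a\})$ then lies in the half-plane where $\operatorname{Spec}(\{a\})$ and $\operatorname{Spec}(\mathfrak s)$ agree. Thus $\operatorname{gap}(\mathfrak s)=\operatorname{gap}(\{a\})$. By the spectral inclusion, this is the minimum in (1). $\square$

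**Corollary 3.** Let $\mathsf d(t)$ be the worst-case total variation distance to stationarity. Evaluating an eigenfunction at a point of maximal modulus gives $e^{-t\operatorname{gap}}\le2\mathsf d(t)$. With Theorem 1, this proves the lower bound.

For the upper bound, apply Proposition 7 to each $a\in\mathfrak s$. Each value of $k_a$ occurs at most twice, so
$$\mathsf d(t)\le C\sum_{i\ge k}i\,e^{-ct\sqrt i/L^2}.$$
For $i\ge k$ we have $\log(i+1)\le3\sqrt{i/k}\,\log(k+1)$. At $t=BL^2\log(k+1)/\sqrt k$, the bound is therefore at most $C\sum_{i\ge1}i\,(i+1)^{-cB/3}$. This is less than $1/4$ when $B=B(q)$ is large. $\square$

## References

- **[ACS]** A. Aggarwal, I. Corwin, D. Schmid, *Periodic directed landscape*, arXiv:2607.18104.
- **[AKSS]** C. Arita, A. Kuniba, K. Sakai, T. Sawabe, *Spectrum in multi-species asymmetric simple exclusion process on a ring*, arXiv:0904.1481.
- **[BS]** M. Balázs, T. Seppäläinen, *Order of current variance and diffusivity in the asymmetric simple exclusion process*, Ann. of Math. 171 (2010).
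- **[vdBS]** M. van den Berg, S. Srisatkunarajah, *Heat equation for a region in $\mathbb R^2$ with a polygonal boundary*, J. London Math. Soc. 37 (1988).
- **[Bi]** P. Billingsley, *Convergence of Probability Measures*, Wiley, 1968.
- **[CFG]** G. Carinci, C. Franceschini, W. Groenevelt, *$q$-Orthogonal dualities for asymmetric particle systems*, Electron. J. Probab. 26 (2021).
- **[CLR]** P. Caputo, T. Liggett, T. Richthammer, *Proof of Aldous' spectral gap conjecture*, J. Amer. Math. Soc. 23 (2010).
- **[DM]** B. Derrida, K. Mallick, *Exact diffusion constant for the one-dimensional partially asymmetric exclusion model*, J. Phys. A 30 (1997).
- **[Fe]** W. Feller, *The asymptotic distribution of the range of sums of independent random variables*, Ann. Math. Statist. 22 (1951).
- **[Fi]** J. Fill, *Eigenvalue bounds on convergence to stationarity for nonreversible Markov chains, with an application to the exclusion process*, Ann. Appl. Probab. 1 (1991).
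- **[GM]** O. Golinelli, K. Mallick, *Spectral gap of the totally asymmetric exclusion process at arbitrary filling*, J. Phys. A 38 (2005).
- **[GS]** L.-H. Gwa, H. Spohn, *Bethe solution for the dynamical-scaling exponent of the noisy Burgers equation*, Phys. Rev. A 46 (1992).
- **[H]** W. Hoeffding, *Probability inequalities for sums of bounded random variables*, J. Amer. Statist. Assoc. 58 (1963).
- **[K]** D. Kim, *Bethe ansatz solution for crossover scaling functions of the asymmetric XXZ chain and the Kardar–Parisi–Zhang-type growth model*, Phys. Rev. E 52 (1995).
- **[Li]** T. Liggett, *Interacting Particle Systems*, Springer, 1985.
- **[LP]** A. Lazarescu, V. Pasquier, *Bethe ansatz and Q-operator for the open ASEP*, J. Phys. A 47 (2014).
- **[Sc]** G. Schütz, *Duality relations for asymmetric exclusion processes*, J. Stat. Phys. 86 (1997).
- **[SS]** D. Schmid, A. Sly, *Mixing times for the TASEP on the circle*, Probab. Theory Related Fields 194 (2026), 1161–1233.
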